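\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hs}{\mathcal H}
\newcommand{\X}{\mathcal X}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Open weakly PIC1 manifolds]{On the smooth rigidity of open
weakly PIC1\\ manifolds under optimal volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M^n,g)$, $n \ge 4$, be a complete simply-connected manifold such
that $M \times \R$ has nonnegative isotropic curvature. We prove that
either $M$ is diffeomorphic to $\R^n$ or
$$\vol B(p,r) = O(r^{n-2}).$$
Without simple connectivity the same holds with the exponent $n-1$.
Both exponents are optimal. He and Lee had obtained the conclusion for
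maximal volume growth.

The proof uses only the weaker condition $Ric_2 \ge 0$. The same
method shows that closed manifolds with lower bounds on $Ric_2$ and
volume and an upper bound on diameter have finitely many homeomorphism
types, and that for $n \ge 5$ their Gromov-Hausdorff limits are
topological manifolds.
\end{abstract}
\maketitle

\section{Introduction}

Isotropic curvature assigns to an orthonormal 4-frame the number
$$R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}.$$
A manifold $M$ is called weakly PIC1 if all the isotropic curvatures of
$M \times \R$ are nonnegative, and PIC1 if its curvature tensor lies in
the interior of the cone so defined.

Starting from Brendle's theorem on Einstein metrics \cite{bre},
Seshadri \cite{ses} showed that a compact simply-connected
almost-Einstein manifold with nonnegative isotropic curvature is
diffeomorphic to a symmetric space. He asked whether positivity of the
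Ricci curvature is enough for such smooth rigidity. For compact
simply-connected manifolds this now follows from the classification
completed by Brendle and Tsiamis \cite{bt}. Much less is known for open
manifolds. Here the basic conjecture, stated by Topping \cite{top}, is
that a complete noncompact PIC1 manifold is diffeomorphic to $\R^n$. In
dimension three PIC1 means $Ric>0$, and the conjecture is a theorem of
Schoen and Yau \cite{sy}. In higher dimensions He and Lee \cite{hl}
proved it by Ricci flow, even for weakly PIC1 metrics, provided that
$$V(r) := \vol B(p,r) \ge c\,r^n .$$

In this paper we find the exact rate of volume growth which forces a
weakly PIC1 manifold to be $\R^n$. For $1 \le k \le n-1$ write
$Ric_k \ge c$ if $\sum_{i=1}^k R(v,e_i,v,e_i) \ge c$ for all
orthonormal $v,e_1,\dots,e_k$. Taking $e_4$ tangent to the factor $\R$,
one sees that a weakly PIC1 manifold has $Ric_2 \ge 0$.

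\begin{thm}\label{ma}
Let $(M^n,g)$, $n \ge 4$, be a complete connected manifold which is
weakly PIC1 or, more generally, has $Ric_2 \ge 0$.
\begin{itemize}
\item[(i)] If $\limsup_{r \to \infty} V(r)/r^{n-2} = \infty$, then the
universal cover of $M$ is diffeomorphic to $\R^n$.
\item[(ii)] If $\limsup_{r \to \infty} V(r)/r^{n-1} = \infty$, then $M$
is diffeomorphic to $\R^n$.
\end{itemize}
\end{thm}

There is no assumption of bounded curvature or of non-collapsing, and
in dimension four the smooth structure obtained is the standard one.
Theorem \ref{ma} comes from the case $k=2$ of the next result, which
can be read as a substitute for the soul theorem.

\begin{thm}\label{gen}
Let $(M^n,g)$, $n \ge 3$, be complete and connected with $Ric_k \ge 0$
for some $1 \le k \le n-1$. If
$\limsup_{r \to \infty} V(r)/r^{n-k} = \infty$, then every compact
subset of $M$ lies in a compact domain built from handles of index at
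most $k-1$. In particular $H_j(M;\mathbb Z)=0$ for $j \ge k$.
\end{thm}

For $Ric_k>0$, Shen \cite{sh1,sh2} obtained such handle decompositions
when the Busemann function is proper, for instance under maximal volume
growth. The group $H_{n-1}$ of a manifold with $Ric \ge 0$ was studied
with minimizing currents by Itokawa and Kobayashi \cite{ik}, and by
Shen and Sormani \cite{ss}.

The argument of \cite{ses} rests on a compactness theorem for metrics
of bounded curvature. Our method gives topological compactness from a
lower bound on $Ric_2$.

\begin{thm}\label{fin}
Let $n \ge 4$ and $v,d>0$.
\begin{itemize}
\item[(i)] There is $C=C(n,v)$ with the following property. If $M^n$ is
complete, $Ric_2 \ge -2$ and $\vol B(p,1) \ge v$, then for every
$0<r \le 1/C$ there is a smoothly embedded closed $n$-disc $\Delta$
with $B(p,r) \subset \Delta \subset B(p,Cr)$.
\item[(ii)] The closed $n$-manifolds with $Ric_2 \ge -2$, $\vol \ge v$
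and $\diam \le d$ have finitely many homeomorphism types, and finitely
many diffeomorphism types if $n \ge 5$.
\item[(iii)] If $n \ge 5$ and manifolds $M_i$ as in (ii) converge to
$X$ in the Gromov-Hausdorff sense, then $X$ is a topological manifold,
homeomorphic to $M_i$ for large $i$.
\end{itemize}
\end{thm}

For a lower bound on sectional curvature, (ii) is due to Grove,
Petersen and Wu \cite{gpw} and (iii) to Perelman (see \cite{kap}). For
a lower PIC1 bound such results are known through Ricci flow
\cite{bcw,lai,st}. Reiser and Zarei \cite{rz} have recently studied the
local topology of manifolds with a lower bound on $Ric_k$, using
partially concave functions and Gromov-Hausdorff convergence. Theirs is
the work closest to Theorem \ref{fin}. No priority is claimed for the
existence of partially convex functions on non-collapsed balls; Lemma
\ref{han} gives an independent construction.

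The products $S^k \times \R^{n-k}$ have nonnegative curvature operator,
so none of the exponents in Theorems \ref{ma} and \ref{gen} can be
lowered. In Theorem \ref{ma} it does not suffice to assume $Ric \ge 0$,
as the Eguchi-Hanson metric shows. Nor does it suffice that $M$ itself
have positive isotropic curvature: by \cite{mw}, the connected sum of
two convex hyperboloids gives such a metric on $S^{n-1} \times \R$ with
$V(r) \ge cr^n$. We do not prove the whole of Topping's conjecture. For
simply-connected PIC1 manifolds the case $V(r)=O(r^{n-2})$ remains
open, and in general the case $V(r)=O(r^{n-1})$.

Let us outline the proofs, which do not use Ricci flow. We try to move
a given compact set, by diffeomorphisms, into thin neighbourhoods of
complexes of smaller and smaller dimension. If this process stops at
dimension $j$, we minimize a weighted $j$-dimensional measure among the
sets that can be reached. The limit is a singular minimal set whose
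mass is bounded independently of the scale of the weight. A
Heintze-Karcher inequality which needs no regularity (Lemma \ref{hk})
then gives $V(r)=O(r^{n-j})$. For Theorem \ref{fin} we apply the same
inequality to the 2-convex hull of a ball.

\section{Proof of Theorems \ref{ma} and \ref{gen}}

Throughout, $M$ is complete and connected. By averaging,
$Ric_k \ge -k\kappa$ implies $Ric_j \ge -j\kappa$ for
$k \le j \le n-1$. For a symmetric bilinear form $A$ let $\tr_P A$ be
its trace on a subspace $P$, and let $\tr_k A$ be the minimum of
$\tr_P A$ over all $k$-planes $P$. Fix a smooth convex function
$\chi:\R \to \R$ with $\chi=0$ on $(-\infty,0]$ and $0<\chi'<1$ on
$(0,\infty)$.

Let $h \ge 0$. Following White \cite{wh}, we say that a compact set
$Z \subset M$ is a {\it $(k,h)$-set at $z \in Z$} if
$$\tr_k \nabla^2 f(z) \le h\,|\nabla f(z)|$$
for every smooth $f$ such that $f|_Z$ has a local maximum at $z$. If
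such an $f$ has $\tr_k \nabla^2 f(z)>0$, then after replacing it by
$f-f(z)-\eps\, d(z,\cdot)^2+\eps'$ we have, on an arbitrarily small
closed ball $O$ about $z$,
\begin{equation}\label{bump}
\tr_k \nabla^2 f>0 \ \text{ on } O, \qquad f(z)>0, \qquad
f<0 \ \text{ on } Z \cap \partial O .
\end{equation}

For $S \subset Z$ let $T_t(S)$ be the set of points $q$ with
$0<d(q,Z) \le t$ whose nearest point in $Z$ is unique and lies in $S$.
Almost every point of $M$ has a unique nearest point in $Z$. For smooth
submanifolds, estimates of the following kind are due to Heintze and
Karcher \cite{hk} and, under intermediate Ricci bounds, to Chahine
\cite{cha}.

\begin{lem}\label{hk}
Suppose that $Ric_k \ge -k\kappa$, where $\kappa \ge 0$, and that $Z$
is a $(k,h)$-set at every point of a Borel set $S \subset Z$. Then for
$0<t<D$,
$$\vol T_D(S) \le \Big(\frac Dt\Big)^{n-k}
\Big(1+\frac{hD}{k}\Big)^k e^{n\kappa D^2}\, \vol T_t(S).$$
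\end{lem}

\begin{proof}
The function $\rho=d(\cdot,Z)$ is locally semiconcave off $Z$. By
Alexandrov's theorem, at almost every $q \in T_D(S)$ it has a second
order Taylor expansion, whose Hessian $A$ is also the derivative at $q$
of the almost everywhere defined field $\nabla \rho$. Fix such a $q$
and let $\gamma:[0,\ell] \to M$ be the unit speed segment from its
nearest point $z \in S$ to $q$. Then $\nabla \rho(q)=\gamma'(\ell)$ and
$A\gamma'(\ell)=0$. We identify the spaces $\gamma'(u)^\perp$ by
parallel transport and put $\mathcal R=R(\cdot,\gamma',\cdot,\gamma')$.

For a continuous, piecewise smooth field $W$ along $\gamma$, let $L(W)$
be the length of the curve $u \mapsto \exp W(u)$. Then
\begin{equation}\label{len}
\rho(\exp W(\ell))-L(W) \le 0 \quad \text{whenever } \exp W(0) \in Z.
\end{equation}
For $W$ normal to $\gamma$, the second variation of the left side is
$$\mathcal Q(W)=A(W(\ell),W(\ell))
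-\int_0^\ell \big(|W'|^2-\mathcal R(W,W)\big).$$
We claim:
\begin{itemize}
\item[(a)] $\mathcal Q(W) \le 0$ if $W(0)=0$.
\item[(b)] If $w \mapsto W_w$ is a linear map from $\gamma'(0)^\perp$
to normal fields with $W_w(0)=w$, then the quadratic form
$w \mapsto \mathcal Q(W_w)$ has $\tr_k \le h$.
\end{itemize}
Statement (a) is immediate from (\ref{len}). For (b), extend the linear
map to $T_zM$ by $W_{\gamma'(0)}=\gamma'$. Choose a smooth
$\psi \le \rho$ near $q$ which has the same value and gradient as
$\rho$ at $q$, and Hessian $A-\eps g$ there. Define $f$ near $z$ by
$$f(\exp_z w)=\psi(\exp W_w(\ell))-L(W_w).$$
Then $f \le 0$ on $Z$, $f(z)=0$ and $\nabla f(z)=\gamma'(0)$. On
$\gamma'(0)^\perp$ the Hessian of $f$ is
$\mathcal Q(W_w)-\eps|W_w(\ell)|^2$. For every $\Lambda>0$ the function
$f+\Lambda f^2$ also has a local maximum on $Z$ at $z$. So there is a
$k$-plane on which $\nabla^2 f+2\Lambda\, df \otimes df$ has trace at
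most $h$. As $\Lambda \to \infty$ these planes subconverge to a plane
in $\gamma'(0)^\perp$ on which $\nabla^2 f$ has trace at most $h$.
Letting $\eps \to 0$ gives (b).

Let $J$ be the Jacobi tensor on $\gamma'^\perp$ with $J(\ell)=I$ and
$J'(\ell)=A$, and let $0<\tau<\ell$. Suppose $J(\tau)w=0$. The field
equal to $0$ on $[0,\tau]$ and to $Jw$ on $[\tau,\ell]$ has
$\mathcal Q=0$. By (a) it maximizes $\mathcal Q$ among fields vanishing
at $0$, so it has no corner, and $w=0$. Thus $J(\tau)$ is invertible.
Put $H=J'(\tau)J(\tau)^{-1}$. If a field $W$ on $[0,\tau]$ is continued
to $[\tau,\ell]$ by $J\,J(\tau)^{-1}W(\tau)$, then
$$\mathcal Q(W)=\langle HW(\tau),W(\tau)\rangle
-\int_0^\tau \big(|W'|^2-\mathcal R(W,W)\big).$$
Apply (b) with $W_w(u)=(1+hu/k)w$ on $[0,\tau]$ to get a $k$-plane $P$.
Then apply (a) with $W(u)=(u/\tau)w$ for $w$ in the orthogonal
complement $P^\perp$ of $P$ in $\gamma'^\perp$. Writing
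$a=\frac{1+hu/k}{1+h\tau/k}$ and $b=\frac u\tau$, we obtain
$$\tr_P H \le \frac{h}{1+h\tau/k}-\int_0^\tau a^2 \tr_P \mathcal R,
\qquad
\tr_{P^\perp} H \le \frac{n-1-k}{\tau}
-\int_0^\tau b^2 \tr_{P^\perp} \mathcal R .$$
Since $0 \le b \le a \le 1$,
$$a^2 \tr_P \mathcal R+b^2 \tr_{P^\perp} \mathcal R
=(a^2-b^2)\tr_P \mathcal R+b^2 Ric(\gamma',\gamma') \ge -n\kappa .$$
Therefore
\begin{equation}\label{jac}
(\log \det J)'(\tau)=\tr H \le
\frac{h}{1+h\tau/k}+\frac{n-1-k}{\tau}+n\kappa\tau .
\end{equation}

Let $s=t/D$. The map
$q \mapsto \exp_q(-(1-s)\rho \nabla \rho)=\gamma(s\ell)$ sends a subset
of full measure of $T_D(S)$ injectively into $T_t(S)$. At a point $q$
as above it is differentiable, with Jacobian $s \det J(s\ell)$.
Integrating (\ref{jac}) over $[s\ell,\ell]$ shows that this Jacobian is
at least $s^{n-k}(1+hD/k)^{-k}e^{-n\kappa D^2}$. The area formula
\cite[3.1.8, 3.2.3]{fed} finishes the proof.
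\end{proof}

Let $K$ and $\Sigma$ be compact subsets of $M$. We say that $\Sigma$
{\it absorbs} $K$ if every neighbourhood of $\Sigma$ contains the image
of $K$ under some diffeomorphism of $M$. This relation is transitive,
and it persists when $\Sigma$ is enlarged or moved by a diffeomorphism.
A compact set will be called {\it $j$-rectifiable} if it is countably
$j$-rectifiable and its Hausdorff measure $\Hs^j$ is finite.

The next lemma says that Federer-Fleming projections respect
absorption. In it, a cell is an open cell either of a smooth
triangulation of $M$ or of a cubical grid in a chart. The star of a
cell $\sigma$ is the union of $\sigma$ and all cells having $\sigma$ as
a face. It is open in $M$.

\begin{lem}\label{ff}
Let $\sigma$ be a cell of dimension at least $j \ge 1$. Let $E$ be a
compact $j$-rectifiable set which meets the star of $\sigma$ only in
$\sigma$ and does not contain $\sigma$. Then there is
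$a \in \sigma \setminus E$ such that, with $\pi$ the radial projection
from $a$ to $\partial \sigma$, the set
$$E'=(E \setminus \sigma) \cup \pi(E \cap \sigma)$$
is compact and $j$-rectifiable, absorbs $E$, and satisfies
$\Hs^j(\pi(E \cap \sigma)) \le C\,\Hs^j(E \cap \sigma)$. The constant
$C$ depends only on $\sigma$, and only on $n$ for a cube in a
$2$-bi-Lipschitz chart.
\end{lem}

\begin{proof}
For any $a \in \sigma \setminus E$ the map $\pi$ is Lipschitz on
$E \cap \bar\sigma$, so $E'$ is compact and $j$-rectifiable. If
$\dim \sigma=j$, then $\pi(E \cap \sigma)$ has measure zero. If
$\dim \sigma>j$, then $E$ is a null set of $\sigma$, and for $a$ in the
middle half of $\sigma$ we have $|d\pi(y)| \le C \diam \sigma/|y-a|$.
The function $a \mapsto |y-a|^{-j}$ is integrable on $\sigma$, so the
measure bound follows by averaging over $a$.

Given a neighbourhood of $E'$ and a small $\delta>0$, take
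$\eta \in C_c^\infty(\sigma)$ with $\eta \ge 0$ and $\eta=1$ on
$a+(1-\delta)(\bar\sigma-a)$. Extend the vector field $\eta(y)(y-a)$ on
$\sigma$ to a smooth field on $M$ with compact support in the star. Its
flow fixes $E \setminus \sigma$. After a long time it has moved each
$y \in E \cap \sigma$ to within $O(\delta)$ of $\pi(y)$. Hence it
carries $E$ into the given neighbourhood.
\end{proof}

Fix a smooth triangulation of $M$. The main step is the following.

\begin{lem}\label{step}
Let $Ric_j \ge 0$, where $1 \le j \le n-1$. Suppose that $K$ is
absorbed by a finite subcomplex $\Sigma_0$ of dimension $j$, but by no
finite subcomplex of smaller dimension. Then for all large $R$,
$$V(R) \le C(n)\, \Hs^j(\Sigma_0)\, R^{n-j}.$$
\end{lem}

\begin{proof}
Choose a smooth function $\lambda$ with $|\nabla \lambda| \le 2$ and
$d(p,\cdot) \le \lambda \le d(p,\cdot)+1$. By Sard's theorem and
continuity of $V$, it is enough to consider a regular value $R$ of
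$\lambda$ such that $\lambda<R/2$ on $\Sigma_0$. On $U=\{\lambda<R\}$
put
$$\phi=\frac{R}{R-\lambda}, \qquad \tilde g=\phi^2 g, \qquad
\theta=d\log \phi=\frac{d\lambda}{R-\lambda}.$$
Then $\phi \ge 1$ and $|\theta| \le 2\phi/R$. The Hessians of the two
metrics are related by
\begin{equation}\label{conf}
\tilde\nabla^2 f=\nabla^2 f-\theta \otimes df-df \otimes \theta
+\langle \theta,df \rangle\, g .
\end{equation}
In particular
$$\tilde\nabla^2 \phi=\phi \Big(\frac{\nabla^2 \lambda}{R-\lambda}
+\frac{|\nabla \lambda|^2}{(R-\lambda)^2}\, g\Big).$$
As $R$ is a regular value, there is $\phi_0>2$ such that
$\tilde\nabla^2 \phi>0$ on $\{\phi \ge \phi_0\}$. Let $N$ be the
compact set $\{\phi \le 2\phi_0\}$. \vspace{2mm}

{\it Step 1: a minimizing set.} Let $\mathcal A$ be the family of
compact $j$-rectifiable subsets of $N$ which absorb $K$. Let $m$ be the
infimum over $\mathcal A$ of the Hausdorff measure $\tilde\Hs^j$ of
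$\tilde g$. Since $\Sigma_0 \in \mathcal A$,
\begin{equation}\label{mass}
m \le 2^j\, \Hs^j(\Sigma_0).
\end{equation}
Also $m>0$. Otherwise take $\Sigma \in \mathcal A$ of very small
measure. Apply Lemma \ref{ff} in turn to the simplices of dimensions
$n,\dots,j+1$ of a finite subcomplex containing $N$. The measure stays
small, so the resulting set contains no $j$-simplex. We can therefore
project once more, into the $(j-1)$-skeleton, contrary to the
hypothesis.

Let $\Sigma_i$ be a minimizing sequence, and let $\mu_i$ be the
restriction of $\tilde\Hs^j$ to $\Sigma_i$. Along a subsequence the
associated varifolds in $(U,\tilde g)$ converge to a varifold
$\mathbf V$, whose weight $\mu=\lim \mu_i$ has total mass $m$. Let
$Z \neq \emptyset$ be the support of $\mu$. Suppose that $\xi$ is a
vector field with compact support in $U$ whose forward flow $\Phi_t$
preserves $N$. Then $\Phi_t(\Sigma_i) \in \mathcal A$, so
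$(\Phi_t)_\# \mathbf V$ has mass at least $m$ for $t \ge 0$. Hence
\begin{equation}\label{var}
\int \widetilde{\operatorname{div}}_P\, \xi \ d\mathbf V(x,P) \ge 0 .
\end{equation}
Take $\xi=-\tilde\nabla \chi(\phi-\phi_0)$ near $N$. The integrand is
negative where $\phi>\phi_0$ and zero elsewhere. So
$Z \subset \{\phi \le \phi_0\}$, which lies in the interior of $N$.

Now let $f|_Z$ have a local maximum at $z$. Then
$\tr_j \tilde\nabla^2 f(z) \le 0$. If not, we could arrange
(\ref{bump}) for $\tilde g$ with $O \subset N$. The field
$-\tilde\nabla \chi(f)$, multiplied by a cutoff supported in the
interior of $O$ and equal to $1$ near $Z \cap O \cap \{f \ge 0\}$,
would then violate (\ref{var}). In view of (\ref{conf}) we conclude
that, for the metric $g$,
\begin{equation}\label{mean}
Z \text{ is a } \big(j,\ 6j\phi(z)/R\big)\text{-set at each } z \in Z.
\end{equation}

{\it Step 2: a lower density bound.} We show that there are
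$c=c(n)>0$ and $r_0>0$ with
\begin{equation}\label{den}
\mu(\tilde B(z,r)) \ge c\,r^j \qquad \text{for } z \in Z,\ r<r_0 .
\end{equation}
The radius $r_0$ may depend on $M$ and $R$. The iteration below is the
one used for the Plateau problem by De Philippis, De Rosa and Ghiraldin
\cite{ddg}.

In $\tilde g$-normal coordinates at $z$, let $Q(l)$ be the open cube of
side $l$ centred at $z$. We only consider $l$ so small, uniformly in
$z \in Z$, that the closed cube $\bar Q(l)$ lies in $N$ and the chart
is $2$-bi-Lipschitz on it. Put $\omega(l)=\limsup_i \mu_i(Q(l))$. We
claim that there are $c_1>0$ and $\beta \in (0,1)$, depending only on
$n$, such that whenever $l/\eps$ is an integer greater than $2$,
\begin{equation}\label{it}
\omega(l)<c_1 \eps^j \quad \Longrightarrow \quad
\omega(l-2\eps) \le \beta^j \omega(l).
\end{equation}

To see this, subdivide $\bar Q(l)$ into cubes of side $\eps$. Starting
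from $\Sigma_i$, apply Lemma \ref{ff} to all cells contained in $Q(l)$,
in order of decreasing dimension $n,\dots,j$. The measure inside $Q(l)$
grows by at most a factor $C(n)$. So for $c_1$ small and $i$ large no
$j$-cell gets filled, and the last stage is possible. We obtain a set
in $\mathcal A$ which has measure zero in $Q(l)$. Outside $Q(l)$ it
consists of $\Sigma_i \setminus Q(l)$ and of the points that were
projected to $\partial Q(l)$.

Points of $\bar Q(l-2\eps)$ never leave that cube. So the cells of the
layer $Q(l) \setminus \bar Q(l-2\eps)$, and those of $\partial Q(l)$,
receive measure only from cells of this layer. Using the bound of Lemma
\ref{ff} cell by cell, we find $C_1=C_1(n)>1$ with
$$m \le \mu_i(N)-\mu_i(Q(l))
+C_1\big(\mu_i(Q(l))-\mu_i(Q(l-2\eps))\big).$$
Since $\mu_i(N) \to m$, this gives
$\omega(l-2\eps) \le (1-1/C_1)\,\omega(l)$ and proves (\ref{it}).

Put $\eta=(1-\beta)/8$ and suppose that
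$\omega(l_0)<c_1(\eta l_0/2)^j$ for some small $l_0$. Define
$l_{\nu+1}=l_\nu-2\eps_\nu$, choosing $\eps_\nu$ between
$\frac12 \eta \beta^\nu l_0$ and $\eta \beta^\nu l_0$ so that
$l_\nu/\eps_\nu$ is an integer. This is possible because
$l_\nu \ge 3l_0/4$ for all $\nu$. By (\ref{it}) and induction,
$\omega(l_\nu) \le \beta^{\nu j}\omega(l_0)<c_1\eps_\nu^j$. Hence
$\mu(Q(l_0/2)) \le \omega(l_0/2)=0$, which contradicts $z \in Z$. So
$\mu(\bar Q(l_0)) \ge \omega(l_0) \ge c_1(\eta l_0/2)^j$ for all small
$l_0$, and (\ref{den}) follows. \vspace{2mm}

{\it Step 3: the volume bound.} From now on balls and volumes refer to
$g$, and $C$ depends only on $n$. For $\nu \ge 0$ let
$$S_\nu=Z \cap \{2^\nu \le \phi<2^{\nu+1}\}, \qquad
S_\nu^+=\{2^{\nu-1}<\phi<2^{\nu+2}\}.$$
Only finitely many $S_\nu$ are nonempty. For $t$ small and
$z \in S_\nu$ we have
$\tilde B(z,2^{\nu-1}t) \subset B(z,t) \subset S_\nu^+$. By
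(\ref{den}), a maximal $2t$-separated subset of $S_\nu$ has at most
$C(2^\nu t)^{-j}\mu(S_\nu^+)$ points. So the closed $t$-neighbourhood
of $S_\nu$ has volume at most $C\,2^{-\nu j}t^{n-j}\mu(S_\nu^+)$. In
particular $\vol Z=0$. By (\ref{mean}) we can apply Lemma \ref{hk} to
$S_\nu$ with $h=12j\,2^\nu/R$ and $D=2R$. The powers of $t$ and of
$2^\nu$ cancel, and we get
$$\vol T_{2R}(S_\nu) \le C R^{n-j} \mu(S_\nu^+).$$
Since $Z \subset B(p,R)$, the sets $T_{2R}(S_\nu)$ cover almost all of
$B(p,R)$. No point lies in more than three of the sets $S_\nu^+$.
Therefore $V(R) \le CmR^{n-j}$, and (\ref{mass}) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}]
Let $K$ be compact. The manifold $M$ is noncompact, so the barycentres
of the $n$-simplices meeting $K$ can be joined by disjoint arcs to
points outside $K$. Take a diffeomorphism $\Phi$, supported near these
arcs, which brings the far end of each arc to its barycentre. If the
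support is thin enough, $\Phi(K)$ contains no $n$-simplex. By Lemma
\ref{ff} with $j=n$, the set $K$ is absorbed by a finite subcomplex of
dimension at most $n-1$.

Let $j \le n-1$ be the least dimension of a finite subcomplex absorbing
$K$. If $j \ge k$, Lemma \ref{step} gives $V(r)=O(r^{n-k})$, contrary
to the hypothesis. So $j \le k-1$. A smooth regular neighbourhood of
this subcomplex is built from handles of index at most $j$, and its
image under some diffeomorphism of $M$ contains $K$.
\end{proof}

By a {\it 1-handlebody} we mean a compact connected domain built from
handles of index $0$ and $1$. The next fact is standard.

\begin{lem}\label{disc}
Let $\Omega$ be a 1-handlebody in a connected manifold $W^n$ without
boundary, $n \ge 4$. If $\pi_1(\Omega) \to \pi_1(W)$ is trivial, then
$\Omega$ lies in the interior of a smooth closed $n$-disc in $W$.
\end{lem}

\begin{proof}
We may assume that there is a single $0$-handle $\Delta_0$. Removing
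its interior does not change $\pi_1(W)$. So in the complement of this
interior, the cores of the $1$-handles are homotopic, with ends fixed,
to arcs in a collar of $\partial \Delta_0$. Since $n \ge 4$, general
position turns the homotopies into an isotopy of disjoint arcs, which
extends to an isotopy of $W$ fixing $\Delta_0$. The union of $\Delta_0$
and the cores absorbs $\Omega$. Hence some diffeomorphism of $W$
carries $\Omega$ into the interior of the disc formed by $\Delta_0$ and
the collar.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ma}]
Balls in the universal cover $\tilde M$ have at least the volume of
their projections. So under the hypothesis of (i), Theorem \ref{gen}
applies to $\tilde M$ with $k=2$. By Lemma \ref{disc}, every ball in
$\tilde M$ lies in a smooth closed disc. Thus $\tilde M$ is the union
of a sequence of such discs, each in the interior of the next. By the
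Palais-Cerf disc theorem the region between two consecutive discs is
diffeomorphic to $S^{n-1} \times [0,1]$. Hence $\tilde M$ is a disc
with an open collar attached, and is diffeomorphic to $\R^n$.

Under the hypothesis of (ii) we know by (i) that $\tilde M$ is
contractible, so $\pi_1(M)$ is torsion-free. We finish with a counting
argument of Anderson \cite{and}. Suppose that a loop $\alpha$ at $p$ of
length $\ell$ has infinite order. Lift $B(p,r)$, less the cut locus, to
$\tilde M$ along the segments from $p$. The translates of this lift by
$\alpha^i$, $0 \le i \le r/\ell$, are disjoint and lie in
$B(\tilde p,2r)$. So Bishop's inequality gives
\begin{equation}\label{count}
\frac r\ell\, V(r) \le \vol B(\tilde p,2r) \le C(n)\, r^n .
\end{equation}
This contradicts the hypothesis. Hence $M=\tilde M$.
\end{proof}

\section{Proof of Theorem \ref{fin}}

Lemma \ref{step} does not give uniform local statements, since we have
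no control of $\Hs^j(\Sigma_0)$. We therefore replace the minimizing
set by a hull in the sense of Harvey and Lawson \cite{hala}.

Let $K \subset B$ be compact sets, with $K$ possibly empty. Let
$\mathcal P$ be the set of smooth functions $u \ge 0$, defined near
$B$, which vanish on $K$ and satisfy $\tr_2 \nabla^2 u>0$ on
$B \cap \{u>0\}$. Let $Z(K,B)$ be the set of their common zeros in $B$.
It is compact and contains $K$. At a zero of $u$ we have
$\nabla^2 u \ge 0$, so $\mathcal P$ is closed under sums. Consequently,
for every compact $F \subset B \setminus Z(K,B)$ some
$u \in \mathcal P$ is positive on $F$. The next lemma is an analogue of
Rossi's local maximum principle.

\begin{lem}\label{hull}
The set $Z=Z(K,B)$ is a $(2,0)$-set at each point of $Z \setminus K$.
\end{lem}

\begin{proof}
Otherwise there are $z \in Z \setminus K$, a ball $O$ disjoint from $K$
and a function $f$ satisfying (\ref{bump}) with $k=2$. The compact set
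$B \cap \partial O \cap \{f \ge 0\}$ misses $Z$. So there is
$u \in \mathcal P$ with $u>f$ on $B \cap \partial O$. The function
$\bar u$ equal to $u+\chi(f-u)$ on $O$ and to $u$ elsewhere is smooth
near $B$. On $O$ it satisfies
$$\nabla^2 \bar u \ge (1-\chi')\nabla^2 u+\chi' \nabla^2 f .$$
Thus $\bar u \in \mathcal P$. But $\bar u(z)=\chi(f(z))>0$, which is
impossible for $z \in Z$.
\end{proof}

\begin{lem}\label{han}
There are $D>5$ and $\delta,\kappa \in (0,1)$, depending only on $n$,
such that if
$$Ric_2 \ge -2\kappa \qquad \text{and} \qquad
V(D) \ge (1-\delta)(D/5)^n\, V(5),$$
then there is a 1-handlebody $\Omega$ with
$B(p,1) \subset \Omega \subset B(p,4)$.
\end{lem}

\begin{proof}
Put $\delta=10^{-n}/2$. We choose first $D$ large and then $\kappa$
small, so that $\Theta=e^{n\kappa(D+4)^2}$ is as close to $1$ as we
wish. Let $K=\bar B(p,1)$ and $B=\bar B(p,4)$.

Suppose that $Z_0=Z(\emptyset,B)$ is nonempty. Almost all of $B(p,D)$
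lies in $Z_0 \cup T_{D+4}(Z_0)$, while $Z_0$ and $T_1(Z_0)$ lie in
$\bar B(p,5)$. Lemmas \ref{hull} and \ref{hk} give
$V(D) \le 2\Theta(D+4)^{n-2}V(5)$, contrary to the hypothesis. Hence
$Z_0$ is empty, and there is a function $u_0$ with
$\tr_2 \nabla^2 u_0>0$ on $B$.

Next suppose that $Z=Z(K,B)$ contains a point $x$ with $d(p,x)=4$. For
$q \in B(p,D)$ outside the cut locus of $p$, let $\Psi(q)$ be the point
of the segment $pq$ at distance $5d(p,q)/D$ from $p$. Let
$G=\Psi^{-1}(B(x,1))$. For $q \in G$ we have $d(p,\Psi(q))>3$, and so
$$d(q,x)<d(q,p)-d(p,\Psi(q))+1<d(q,p)-2<d(q,K).$$
Thus almost all of $G$ lies in $Z \cup T_D(Z \setminus K)$. As before,
$$\vol G \le 2\Theta D^{n-2}V(5).$$
On the other hand $B(x,1) \subset B(p,5) \subset B(x,9)$, so
$\vol B(x,1) \ge 10^{-n}V(5)$ by the Bishop-Gromov inequality. The map
$\Psi$ is injective with Jacobian at least $\Theta^{-1}(5/D)^n$, and it
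sends the complement of $G$ into $B(p,5) \setminus B(x,1)$. Therefore
$$V(D) \le \Theta\big(1-10^{-n}+2 \cdot 5^n D^{-2}\big)(D/5)^n\, V(5).$$
This again contradicts the hypothesis.

So some $u_1 \in \mathcal P$ vanishes on $K$ and is positive on the
sphere $\{d(p,\cdot)=4\}$. For $\Lambda$ large, the maximum of
$u=u_0+\Lambda u_1$ on $K$ is less than its minimum on this sphere, and
$\tr_2 \nabla^2 u>0$ on $B$. After a $C^2$-small perturbation $u$ is a
Morse function with the same properties. Its critical points in $B$
then have index at most $1$. Choose a regular value $c$ between that
maximum and that minimum, and let $\Omega$ be the component of
$B \cap \{u \le c\}$ containing $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fin}(i) and (ii)]
All constants depend only on $n$ and $v$. For $r \le 1$ the ratio
$V(r)/r^n$ lies between two positive constants. Consider the scales
$r_i=(D/5)^i r$, as long as $r_i^2 \le \kappa$ and $Dr_i \le 1$. Each
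time the volume hypothesis of Lemma \ref{han} fails for $r_i^{-2}g$,
the ratio drops by the factor $1-\delta$ between the radii $5r_i$ and
$5r_{i+1}$. This can happen only a bounded number of times in a row.
Hence there is $C_1$ such that for each $r \le 1/C_1$ some 1-handlebody
$\Omega(r)$ satisfies
$$B(p,r) \subset \Omega(r) \subset B(p,C_1 r).$$

Let $s=C_1r$ and $R=\Lambda s$, where $\Lambda$ is a large constant and
$r$ is so small that $2R \le 1/C_1$. Let $W$ be the interior of
$\Omega(2R)$. The group $\pi_1(B(p,s),p)$ is generated by loops of
length less than $3s$. If one of them were nontrivial in the free group
$\pi_1(W)$, it would have infinite order there. Since
$B(p,2R) \subset W$, the proof of (\ref{count}) applies in the
universal cover of $W$, and it would give
$(\Lambda/3)V(R) \le C(n)R^n$. This is false for $\Lambda$ large. So
$\pi_1(\Omega(r)) \to \pi_1(W)$ is trivial, and Lemma \ref{disc} proves
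(i).

In (ii), the volumes of all unit balls are bounded below in terms of
$n,v,d$. By (i), every ball of radius $r \le 1/C$ is contractible in
the concentric ball of radius $Cr$. The class is also Gromov-Hausdorff
precompact. For $n \ge 4$, a precompact class of closed $n$-manifolds
with a common contractibility function has finitely many homeomorphism
types \cite{gpw,fer}. For $n \ge 5$ each of these contains finitely
many diffeomorphism types \cite{ks}.
\end{proof}

We turn to (iii), and assume $n \ge 5$. Let $\X$ be the pointed
Gromov-Hausdorff closure of the set of rescalings $(\Lambda M,p)$, with
$\Lambda \ge 1$ and $M$ as in (ii). It is compact, and it contains the
tangent cones of its members at all points.

A {\it generalized $n$-manifold} is a finite-dimensional, locally
compact, locally contractible metric space with the local homology of
$\R^n$. Write $\D$ for the closed 2-disc. A space has the {\it disjoint
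discs property} if any two maps of $\D$ into it can be approximated by
maps with disjoint images. We need the following known facts.

\begin{itemize}
\item[(A)] (\cite{pet,gpw}; the proofs are local and apply to pointed
limits.) Because of the uniform contractibility given by (i), every
$Y \in \X$ is a generalized $n$-manifold, and there is a constant
$L \ge 1$ with the following property. Let $P$ be a finite simplicial
2-complex, $P'$ a subcomplex containing all vertices, and $f:P' \to Y$
a map with $\diam f(\sigma \cap P') \le t \le 1/L$ for each closed
simplex $\sigma$. Then $f$ extends to $P$ with
$\diam f(\sigma) \le Lt$. By subdividing, it follows that any map of
$P$ into a fixed ball of $Y$ can be transplanted to an $\eps$-close
member of $\X$ with error $O(\eps)$, uniformly in the map.
\item[(B)] (\cite{cc}.) Tangent cones of $Y \in \X$ are metric cones.
Outside a closed set of Hausdorff dimension at most $n-2$, all
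sufficiently small balls of $Y$ are almost Euclidean. A metric space is
a manifold wherever this holds, by the Reifenberg theorem of \cite{cc}.
\item[(C)] (Quinn \cite{qui} and Edwards, see \cite{dav}.) A connected
generalized $n$-manifold, $n \ge 5$, with a manifold point and the
disjoint discs property is a manifold.
\item[(D)] (Daverman \cite[\S 26]{dav}.) Let $Y'$ be a generalized
manifold in which any map of an arc and any map of $\D$ can be
approximated by maps with disjoint images. Then $Y' \times \R$ has the
disjoint discs property.
\end{itemize}
By (A), (B) and (C), an open subset of a member of $\X$ is a manifold
as soon as it has the disjoint discs property.

\begin{lem}\label{tan}
Let $\mathcal C \subset \X$ be a closed set consisting of manifolds.
Let $Y \in \X$ and let $U \subset Y$ be open. If all tangent cones at
points of $U$ belong to $\mathcal C$, then $U$ is a manifold.
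\end{lem}

\begin{proof}
Let $0<\eta,\delta \le 1/4$. Call $(Y_1,y) \in \X$
{\it $(\eta,\delta)$-good} if any maps $f_1,f_2:\D \to Y_1$ can be
moved by at most $\eta$, and only on the sets $f_i^{-1}(B(y,5))$, to
maps $f_1',f_2'$ such that $f_1'(\D) \cap B(y,2)$ has distance at least
$\delta$ from $f_2'(\D)$. We claim that for each $\eta$ there is
$\delta(\eta)$ such that all spaces in some neighbourhood of
$\mathcal C$ are $(\eta,\delta(\eta))$-good.

By compactness it suffices to work near one $(Y_0,y_0) \in \mathcal C$.
Let $t$ be small and let $A$ be a finite $t$-dense subset of
$B(y_0,5)$. Let $P$ be the complex whose simplices are the subsets of
$A$ with at most three points and diameter at most $6t$. Extend the
inclusion of $A$ to $P$ by (A). Since $Y_0$ is a manifold of dimension
at least $5$, this extension has two $t$-approximations with disjoint
images. Transplant them to a space $(Y_1,y)$ close to $(Y_0,y_0)$. We
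obtain maps $\alpha_1,\alpha_2:P \to Y_1$ whose images are at least a
fixed distance $\delta>0$ apart. We also obtain a map
$\iota:A \to Y_1$ which changes distances by at most $t$ and has image
$2t$-dense in $B(y,4)$. For each vertex $a$ of a simplex $\sigma$, the
set $\alpha_i(\sigma)$ lies within $10Lt$ of $\iota(a)$.

Given $f_i$, triangulate $\D$ so that the simplices have images of
diameter at most $t$. Let $P_i$ be the union of the closed simplices
whose images meet $B(y,3)$. Send each vertex $w$ of $P_i$ to a point
$a \in A$ with $d(\iota(a),f_i(w)) \le 2t$. This defines a simplicial
map $P_i \to P$, and on $P_i$ we let $f_i'$ be its composition with
$\alpha_i$. Put $f_i'=f_i$ on the simplices disjoint from $P_i$, and
extend over the rest of $\D$ by (A). The displacement is $O(L^2t)$,
which is at most $\eta$ for $t$ small. Outside $P_i$ the map $f_i'$
misses $B(y,5/2)$. This proves the claim.

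By volume doubling there is $N$ such that, for $r \le 1$, every finite
$r$-separated subset of $Y$ is a union of $N$ classes which are
$12r$-separated. Put
$$\eta_1=\tfrac14, \qquad
\eta_{l+1}=\tfrac18 \min\{\eta_l,\delta(\eta_l)\}.$$
Let $\mathcal N$ be a closed neighbourhood of $\mathcal C$ whose
members are $(\eta_l,\delta(\eta_l))$-good for all $l \le N$. Let $F_m$
be the set of $x \in Y$, at distance at most $m$ from the base point,
such that $(r^{-1}Y,x) \in \mathcal N$ for all $r \le 1/m$. The sets
$F_m$ are compact and cover $U$.

Fix $f_1,f_2:\D \to Y$ and $r \le 1/m$. Divide a maximal $r$-separated
subset of $F_m$ into $N$ classes as above. For $l=1,\dots,N$ in turn,
modify the two maps at each point $x$ of the $l$-th class, using that
$(r^{-1}Y,x)$ is $(\eta_l,\delta(\eta_l))$-good. Modifications within
one class do not interact. Those made for later classes move the maps
by at most $\delta(\eta_l)r/7$ in total. So the final images do not
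meet in any of the balls $B(x,r)$, and these balls cover $F_m$. The
total displacement is less than $r$.

Hence the pairs of maps whose images do not meet in $F_m$ form an open
dense subset of the complete metric space $C(\D,Y)^2$. By Baire's
theorem $U$ has the disjoint discs property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fin}(iii)]
First let $Y=Y' \times \R$ belong to $\X$. By the K\"unneth formula,
$Y'$ is a generalized $(n-1)$-manifold. Small balls of $Y'$ are almost
Euclidean wherever those of $Y$ are. So by (B), $Y'$ is a manifold
outside a closed set of codimension at least two. Such a set is nowhere
dense and separates no connected open set, so any arc can be pushed off
it. As $n-1 \ge 4$, general position then separates the arc from a
given disc. By (D), $Y$ is a manifold.

Next let $Y \in \X$ be a metric cone whose base point is its vertex
$o$. Its tangent cones at other points split off a line, and the
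members of $\X$ which split off a line form a closed set. By Lemma
\ref{tan}, $Y \setminus \{o\}$ is a manifold. Let $f:\D \to Y$ be a map
and let $s>0$ be small. Transplant $f$, with error much less than $s$,
to a smooth $(M,p) \in \X$ close to $(Y,o)$. By (i) there is an
$n$-disc $\Delta$ with $B(p,s) \subset \Delta \subset B(p,Cs)$. Perturb
the map so that it misses an interior point of $\Delta$, push it
radially out of the interior of $\Delta$, and transplant it back to
$Y$. The new map misses $o$ and is within $O(s)$ of $f$. General
position in $Y \setminus \{o\}$ now shows that $Y$ has the disjoint
discs property, so it is a manifold.

The cones just considered form a closed subset of $\X$, which by (B)
contains all tangent cones of $X$. So $X$ is a manifold by Lemma
\ref{tan}. Finally, by \cite{pet} there are homotopy equivalences
$M_i \to X$ whose homotopies have tracks of diameter tending to zero in
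$X$. By the theorem of Chapman and Ferry \cite{cf}, these maps are
homotopic to homeomorphisms for large $i$.
\end{proof}

\end{document}
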